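\documentclass[10pt]{amsproc}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{construction}[lemma]{Construction}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{notation}[lemma]{Notation}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\ade}{\mathbb{A}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
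\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\lsim}{\lessapprox}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\He}{He}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\End}{End}

\title[The second moment of $3$-torsion]{The second moment of $3$-torsion in quadratic class groups, via the minimal orbit of $\mathfrak{so}_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mean of $|\Cl(K)[3]|^2$ is $6$ over imaginary quadratic fields and $22/9$ over real quadratic fields, with a power-saving error term. These are the values predicted by Cohen and Lenstra. It follows that a positive proportion of quadratic fields (at least $7/16$ of the imaginary ones and $23/144$ of the real ones) have class number divisible by $3$. The proof parametrizes pairs of binary cubic forms by isotropic planes in $\mathfrak{sl}_3$, that is, by points of the minimal nilpotent orbit of $\mathfrak{so}_8$. These points are counted using the arithmetic of pure cubic fields and the equidistribution of $\PGL_3$-orbits in $\Spin_8$.
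\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns a question going back to Davenport--Heilbronn and Cohen--Lenstra: how is the $3$-torsion in class groups of quadratic fields distributed? Our starting point is \cite{Dev}. There, Devalapurkar finds Bhargava's cubes on the dual side of relative geometric Langlands, and proposes that the next variety in the same series, the closure $\overline{\co}$ of the minimal nilpotent orbit of $\mathfrak{so}_8$, be used to count torsion in class groups. He has in mind the action of $\SL_2^{\times 4}$ and $4$-torsion. We let $\PGL_3\subseteq \SO_8$ act instead, and obtain a new moment at an odd prime.

\begin{notation}
The letter $D$ denotes a fundamental discriminant, and $h_3(D)=|\Cl(\QQ(\sqrt D))[3]|$. There are $\frac{3}{\pi^2}X+O(X^{1/2})$ such $D$ of either sign with $|D|\le X$.
\end{notation}

\begin{theorem}[The second moment of $3$-torsion]\label{thm:main}
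There is $\theta>0$ such that
\begin{align*}
\sum_{-X\le D<0}h_3(D)^2&=6\cdot\frac{3}{\pi^2}X+O(X^{1-\theta}),\\
\sum_{0<D\le X}h_3(D)^2&=\frac{22}{9}\cdot\frac{3}{\pi^2}X+O(X^{1-\theta}).
\end{align*}
In particular, the mean number of surjections $\Cl(\QQ(\sqrt D))\to(\Z/3)^2$ is $1$ for $D<0$ and $1/9$ for $D>0$.
\end{theorem}

\begin{remark}
The heuristics of \cite{CL} predict that the mean number of surjections onto an abelian group $M$ of odd order is $1$ for $D<0$ and $1/|M|$ for $D>0$. For $M=\Z/3$ this is the theorem of Davenport and Heilbronn \cite{DH}. To our knowledge, no other nontrivial $M$ had been treated; see \cite{El} for a recent survey. Even the order of magnitude in Theorem~\ref{thm:main} was open: the best upper bound we know of is $X^{23/18+\epsilon}$, due to Heath-Brown and Pierce \cite{HBP}. (See \cite{CK} for pointwise bounds.) Much more is known at the prime $2$ \cite{FK,Sm} and over function fields \cite{EVW,LL}.
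\end{remark}

The first moment shows that the class number is often prime to $3$, but it cannot show that the class number is often divisible by $3$. Improving on Soundararajan \cite{So}, Heath-Brown \cite{HB} showed that the latter happens for $\gg X^{9/10-\epsilon}$ discriminants of either sign. The second moment gives a positive proportion.

\begin{corollary}\label{cor:div}
Among imaginary (resp.\ real) quadratic fields, those with class number divisible by $3$ have lower density at least $7/16$ (resp.\ $23/144$). Those whose class group has $3$-rank exactly one have lower density at least $5/12$ (resp.\ $17/108$).
\end{corollary}

These four numbers are $0.4375$, $0.1597$, $0.4167$ and $0.1574$ to four places. The densities predicted by Cohen and Lenstra are $0.4399$, $0.1598$, $0.4201$ and $0.1575$.

\begin{corollary}\label{cor:cubic}
A positive proportion of the integers of either sign are discriminants of cubic fields. Over cubic fields $K$ with fundamental discriminant, ordered by discriminant, the mean of $|\Cl(K)[3]|$ is $4/3$ in the complex case and $10/9$ in the totally real case.
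\end{corollary}

Here is the plan of the proof. We must count pairs $(g,g')$ of binary cubic forms with $\Disc(g')=-27\Disc(g)$. Fix the leading coefficient $n$ of $g'$. Then such a pair comes from a basis $(A,B)$ of an isotropic plane in $\mathfrak{sl}_3$: the form $g$ is $n\det(sA+tB)$, and $g'$ is essentially $n$ times the characteristic polynomial of $[A,B]$. The count for each $n$ becomes the integral of a theta series on $\Spin_8$ over a $\PGL_3$-orbit of volume about $n^3$. These orbits equidistribute, by a theorem of Einsiedler--Margulis--Mohammadi--Venkatesh \cite{EMMV}.

The theta series is unbounded, and the main difficulty is to control the cusp. The vectors $A$ are counted by ideal classes of the pure cubic fields $\QQ[A]$. Given $A$, there are only $O(1)$ choices for $B$, unless a certain lattice of rank $6$ has a short vector. Such a vector is itself a pair of cubic forms, of \emph{smaller} discriminant. This bounds the second moment in terms of itself, and the resulting inequality forces the bound $X^{1+\epsilon}$ (Theorem~\ref{thm:upper}). This part of the argument uses no dynamics.

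\begin{remark}
The bivectors $A\wedge B$ form the minimal nilpotent orbit of $\mathfrak{so}(\mathfrak{sl}_3)$, and $A\wedge B\mapsto[A,B]$ is the moment map for $\SL_3$. The proof of Proposition~\ref{prop:torsor} shows that the generic stabilizer is the $3$-torsion of the centralizer of $[A,B]$. The same holds for $\SL_2$ acting on binary cubic forms. In the notation of \cite[Section 4]{Dev}, we are therefore passing from the group scheme $\check J[3]$ for $\SL_2$ to the one for $\SL_3$. This is how the parametrization was found, but no sheaf theory enters the proofs, and we do not address the conjectures of \cite{Dev}.
\end{remark}

\begin{remark}
Several ingredients have a history. Over a field, the parametrization is a form of Haile's theorem on the Clifford algebra of a binary cubic form \cite{Ha}, and is a special case of the geometry of $3\times3\times3$ cubes in \cite{BH}. Pencils of $3\times3$ matrices were related to modules over cubic rings in \cite{Bh2}. Cubic forms are counted with a fixed leading coefficient in \cite{BHS}, and a second moment for $2$-Selmer groups is bounded in \cite{BSS}. Combining equidistribution with a separate estimate in the cusp is the strategy of \cite{EMM}; see \cite{EV,SSS} for other uses of dynamics in counting arithmetic orbits. Finally, our count is $3$ times the product of its local densities, a phenomenon of the kind studied in \cite{BR}.
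\end{remark}

\section{Some properties of binary cubic forms}

Throughout, $X$ is large, and $Y\lsim Y'$ means that $Y\ll_\epsilon X^\epsilon Y'$ for every $\epsilon>0$. All auxiliary parameters lie between $X^{-O(1)}$ and $X^{O(1)}$. We use two standard facts about a nonzero integer $r$ of size $X^{O(1)}$ without comment: any fixed power of its number of divisors is $\lsim1$, and there are $\lsim 1$ integers of size $X^{O(1)}$ composed of primes dividing $r$.

\begin{notation}
Let $g=g_0s^3+g_1s^2t+g_2st^2+g_3t^3$. Write $\Disc(g)$ for its discriminant, $c(g)$ for its content, and $\He_g$ for its Hessian, normalized to have leading coefficient $\He(g)=g_1^2-3g_0g_2$. A \emph{class} is an $\SL_2(\Z)$-orbit of integral forms. Let $U\subseteq\SL_2$ be the group of substitutions $s\mapsto s+rt$. Taking first columns identifies $\SL_2(\Z)/U(\Z)$ with the set of primitive $e\in\Z^2$. If $\gamma$ has first column $e$, then $g\circ\gamma$ has leading coefficient $g(e)$, and $\He(g\circ\gamma)=\He_g(e)$.
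\end{notation}

\begin{definition}
A \emph{pair} consists of binary cubic forms $(g,g')$ with $\Disc(g')=-27\Disc(g)$. Its \emph{discriminant} is $\Delta=\Disc(g)$. We always write $m=g_0$ and $g'=nu^3+3n_1u^2v+3n_2uv^2+n_3v^3$, so that
\begin{equation}\label{eq:disc}
\Delta=n^2n_3^2-6nn_1n_2n_3-3n_1^2n_2^2+4nn_2^3+4n_1^3n_3.
\end{equation}
Let $\mathcal D_p=\Z_p\smallsetminus p^2\Z_p$ for odd $p$, and let $\mathcal D_2\subseteq\Z_2$ be the union of the classes $1\bmod 4$ and $8,12\bmod{16}$. A pair is \emph{good at $p$} if the $g_i$, $n$, $n_i$ lie in $\Z_p$ and $\Delta\in\mathcal D_p$. A pair over $\QQ$ is \emph{good} if it is good at every $p$.
\end{definition}

\begin{lemma}\label{lem:local}
Let $(g,g')$ be good at $p$.
\begin{enumerate}
\item The reduction of $g$ has a simple root in $\PP^1(\overline{\FF}_p)$. So does that of $g'$ if $p\neq3$.
\item The quadratic form $\He_{g'}/9$ represents a unit.
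\item Each of $g,g'$ takes a value on $\Z_p^2$ which is not divisible by $p^2$.
\item If $p=7$ and $r\in\QQ_7^\times$, there is a primitive class of vectors $e$ modulo $49$ on which $g(e)/r$ is not a cube. The same holds for $g'$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (a) fails for $g$, we may assume that $p$ divides $g_1,g_2,g_3$. Then $p^2\mid\Delta$, and $\Delta\equiv0,4\bmod16$ if $p=2$. The same argument applies to $g'$, since $-27\mathcal D_p=\mathcal D_p$ for $p\ne3$. The form in (b) is integral of discriminant $\Delta$, hence primitive. If (c) fails, evaluating at $(1,0)$, $(0,1)$ and $(1,\pm1)$ gives $p^4\mid\Delta$.

For (d), suppose first that $g$ has a simple root in $\PP^1(\FF_7)$. Then it takes values of valuation $0$ and of valuation $1$. Otherwise $g$ is irreducible modulo $7$. Its eight values on $\PP^1(\FF_7)$ cannot all lie in the cube class of one element $a$, since the smooth cubic $aw^3=g(s,t)$ has at most $13$ points.
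\end{proof}

Put $\kappa=1$ if $D<0$ and $\kappa=3$ if $D>0$.

\begin{lemma}\label{lem:classes}
Let $D\ne1,-3$. In good pairs of discriminant $D$, there are $h_3(D)$ classes of $g$ and $\kappa h_3(D)$ classes of $g'$. All stabilizers are trivial. In each case exactly one class is reducible, and it contains a form with leading coefficient $0$ and $\He\in\{1,9\}$.
\end{lemma}

\begin{proof}
By the Delone--Faddeev correspondence and class field theory \cite{DH,BST}, the $\GL_2(\Z)$-orbits of $g$ correspond to $(h_3(D)-1)/2$ cubic fields and the ring $\Z\times\co_{\QQ(\sqrt D)}$. Each field gives two classes, and the last ring gives one. The count for $g'$ is \cite[Corollary 14]{Bh1}. A form with nontrivial stabilizer has square discriminant. If the leading coefficient vanishes, then $D=g_1^2(g_2^2-4g_1g_3)$, resp.\ $D=n_1^2(4n_1n_3-3n_2^2)$. This forces $g_1=\pm1$, resp.\ $n_1=\pm1$, and leaves a single orbit under $\pm U(\Z)$.
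\end{proof}

\begin{notation}
Let $\sigma$ be the infimum of the $s$ with $\sum_{|D|\le X}h_3(D)^2\ll X^s$. Trivially $1\le\sigma\le2$. Write a nonzero discriminant as $\Delta=D\,k(\Delta)^2$, allowing $D=1$. Let $\nu(\Delta)$ be the sum of $c(g)$ over all classes of discriminant $\Delta$.
\end{notation}

\begin{lemma}\label{lem:nu}
For $k_0\ge1$, we have
$$\sum_{0<|\Delta|\le Y,\ k(\Delta)\ge k_0}\nu(\Delta)\nu(-27\Delta)\lsim Y^\sigma k_0^{-1/2}.$$
\end{lemma}

\begin{proof}
By class field theory there are $\lsim h_3(D)$ \'etale cubic algebras $\cK$ of any given discriminant $Dk_1^2$ \cite[Section 6]{DW2}. The orders of $\cK$, counted by index, have Dirichlet series $\zeta_\cK(s)\zeta_\cK(2s)^{-1}\zeta(2s)\zeta(3s-1)$ \cite{DW1,Na}. So there are $\lsim h_3(D)\max\{j:j^3\mid k\}$ classes of discriminant $Dk^2$. A form of content $c$ is $c$ times a form of discriminant $D(k/c^2)^2$. Writing $k=ab^2$ with $a$ squarefree, we get $\nu(Dk^2)\lsim h_3(D)b$. By Scholz's reflection theorem, the same bound holds for $\nu(-27Dk^2)$. The sum is therefore $\lsim Y^\sigma\sum_{ab^2\ge k_0}(ab)^{-2}\ll Y^\sigma k_0^{-1/2}$.
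\end{proof}

\begin{construction}\label{cstr:norm}
The following norm goes back to Hermite and Julia. Fix real forms $g_\pm$ of discriminant $\pm1$ whose stabilizers in $\SL_2(\RR)$, which have orders $3$ and $1$, lie in $\SO_2$. A real form of discriminant $\Delta\ne0$ can be written as $g=|\Delta|^{1/4}g_\pm\circ\gamma$ with $\gamma\in\SL_2(\RR)$. Put $|e|_g=|\gamma e|$, and let $\lambda(g)<2$ be the minimum of $|e|_g$ on $\Z^2\smallsetminus0$. Since $g_\pm$ and its Hessian have no common zero,
\begin{equation}\label{eq:norm}
|e|_g^2\asymp|\Delta|^{-1/6}|g(e)|^{2/3}+|\Delta|^{-1/2}|\He_g(e)|.
\end{equation}
In particular, the reducible classes of Lemma~\ref{lem:classes} have $\lambda\ll|D|^{-1/4}$.
\end{construction}

We recall two facts about a unimodular lattice in $\RR^2$ with minimum $\lambda$. First, a symmetric convex set of area $a$ contains $O(1+a)$ primitive vectors. Second, fix $\psi\in C_c^\infty(\RR^2\smallsetminus0)$ and a set of residue classes making up a proportion $\mathfrak d$ of the primitive classes to a fixed modulus. For $R\geq 2$, M\"obius inversion shows that the sum over primitive vectors in these classes satisfies
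\begin{equation}\label{eq:prim}
\sum_e\psi(e/R)=\frac{\mathfrak d R^2}{\zeta(2)}\int\psi+O\big((R/\lambda)\log(2R/\lambda)\big).
\end{equation}

\begin{lemma}\label{lem:vectors}
\begin{enumerate}
\item Let $g$ be integral of discriminant $\Delta\ne0$. The number of primitive $e$ with $|g(e)|\le M$ and $|\He_g(e)|\le X^{O(1)}$ is $\lsim1+M^{2/3}|\Delta|^{-1/6}$.
\item Let $g$ be either member of a good pair of discriminant $D$, and let $r\ne0$ be an integer. Fix $\epsilon>0$, and let $R\ge X^\epsilon/\lambda(g)$. Then there are $\gg R^2$ primitive $e$ with $|e|_g\le R$ such that $g(e)$ is positive and $\asymp|D|^{1/4}R^3$, neither $4$ nor $9$ divides $g(e)$, the ratio $g(e)/r$ is not a cube, and $\gcd(g(e),r)\le X^\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), the bound \eqref{eq:norm} gives $|e|_g\le X^{O(1)}$. The part of the region $|g_\pm|\le a^3$ within this distance of the origin is covered by a disc of radius $O(a)$ and $O(\log X)$ centered rectangles of area $O(a^2)$ along the real zero lines of $g_\pm$. Take $a^3=M|\Delta|^{-1/4}$.

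For (b), Lemma~\ref{lem:local}(c),(d) and \eqref{eq:prim} give $\gg R^2$ vectors satisfying all conditions but the last. A multiple root of $g$ modulo $p\ge5$ does not lift modulo $p^2$, as $p^2\nmid D$. So $g$ has $\lsim1$ roots in $\PP^1(\Z/k)$ when $k$ is prime to $6$, and $k\mid g(e)$ for $\lsim1+R^2/k$ of our vectors. The sum of this over the divisors $k\ge X^\epsilon/6$ of $r$ is $o(R^2)$.
\end{proof}

\section{Some properties of isotropic planes in $\mathfrak{sl}_3$}

Let $V=\mathfrak{sl}_3$, with the quadratic form $Q(A)=\frac12\Tr(A^2)$ of signature $(5,3)$. Let $H=\PGL_3$, acting by conjugation. We use the Frobenius norm on $V(\RR)$.

\begin{definition}
A \emph{frame} is a basis $(A,B)$ of a plane in $V$ on which $Q$ vanishes. Frames form an irreducible variety $\cF$ of dimension $13$. Put $C=[A,B]$. The \emph{invariants} $(f,x,y)$ of a frame are defined by
$$f(s,t)=\det(sA+tB),\qquad\det(u+vC)=u^3-3xuv^2+yv^3.$$
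The frame \emph{represents} $(g,g')$, where $n\ne0$, if
$$g=nf,\qquad g'=n\det\big(u+v(C+\beta')\big),\qquad\beta'=n_1/n.$$
The condition on $g'$ says that
\begin{equation}\label{eq:xy}
n^2x=n_1^2-nn_2=\He(g')/9,\qquad n^3y=n^2n_3-3nn_1n_2+2n_1^3.
\end{equation}
\end{definition}

\begin{construction}\label{cstr:diag}
Work in characteristic zero, and suppose that $f_0=\det A\neq0$. By Cayley--Hamilton, $A^3=f_0$. Replace $B$ by $B-\beta A$, where $\beta=f_1/3f_0$. This does not change $C$, and makes $f_1=0$. Let $\omega$ be a primitive cube root of unity, and put $\sqrt{-27}=(1-\omega^2)^3$. Since $\Tr(A^jB)=0$ for $j=0,1,2$, we can write
$$B=B_++B_-,\qquad AB_\pm=\omega^{\pm1}B_\pm A.$$
In an eigenbasis of $A$, the matrices $B_\pm$ are supported on the two $3$-cycles, and $\eta=B_+B_-$ is diagonal, with entries $B_{ij}B_{ji}$. We have $C=C_++C_-$ with $C_\pm=(1-\omega^{\mp1})AB_\pm$, and $C_+C_-=3\omega^2A^2\eta$. Expanding $Q(B)=0$, $f_2=\Tr(AB^2)$, $6x=\Tr(C^2)$, $f_3=\det B$ and $y=\det C$ gives
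\begin{equation}\label{eq:eta}
\begin{gathered}
\Tr\eta=0,\qquad\Tr(A\eta)=-\omega^2f_2,\qquad\Tr(A^2\eta)=\omega x,\\
2\det B_\pm=f_3\pm y/(\sqrt{-27}f_0).
\end{gathered}
\end{equation}
If also $f_2=0$, then $\eta$ is a multiple of $A$, and so
\begin{equation}\label{eq:cardano}
C_+C_-=x,\qquad C_\pm^3=\alpha_\pm:=\tfrac12\big(y\pm\sqrt{-27}f_0f_3\big).
\end{equation}
\end{construction}

\begin{lemma}\label{lem:frames}
Let $(A,B)$ be a frame over a field of characteristic zero.
\begin{enumerate}
\item We have $y^2-4x^3=\Disc(f)$, and $\det(u+vC+sA+tB)=\det(u+vC)+f(s,t)$.
\item If $A,B$ do not act absolutely irreducibly, then $x=0$ and $f$ is the cube of a linear form over the algebraic closure. The same holds for the reduction modulo $p\ge5$ of a frame with entries in $\Z_p$.
\item If $(A,B)$ represents $(g,g')$ and $m\ne0$, then $(A^*,B^*)=(A^{-1},A^{-1}(C+\beta'))$ is a frame which represents $(g',g(s,3t))$. Its commutator is $3A^{-1}B-3\beta$.
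\item If the field is $\QQ$ and $\det A$ is not a cube, then $(\He(f),x)\ne(0,0)$. Moreover, any rational frame with the same invariants is conjugate to $(A,B)$ by a unique element of $H(\QQ)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) It suffices to treat a generic frame. The group $\SL_2$ acts on frames by change of basis, without changing $C$. For the first identity we may thus assume $f_1=f_2=0$. It then reads $\alpha_+\alpha_-=x^3$, which follows from \eqref{eq:cardano}. Next, $\Tr(AC)=\Tr(A^2C)=0$, and $\Tr(AC^2)$ is a multiple of $\Tr(A^3\eta)=0$. The same holds with any $sA+tB$ in place of $A$, and this gives the second identity.

(b) If the action is reducible, it has a one-dimensional subquotient. Then $u^3+f(s,t)$ has a linear factor, so $f$ is a cube. Also $y=0$, since $C$ vanishes on that subquotient. Now $x=0$ by (a).

(c) We have $\Tr A^{-1}=\Tr A^{-2}=0$. The matrix $A^{-1}C=(1-\omega^2)B_++(1-\omega)B_-$ is nonzero, traceless and orthogonal to the powers of $A$, and $Q(A^{-1}C)=3\Tr\eta=0$. So $(A^*,B^*)$ is a frame. Its commutator is
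$$A^{-1}(2B-A^{-1}BA-ABA^{-1})=3A^{-1}(B_++B_-).$$
Taking determinants shows that it represents $(g',g(s,3t))$.

(d) The matrices $B_\pm$ are Galois conjugate, so both are nonzero. Their kernels are $A$-stable, and $A$ is irreducible over $\QQ(\omega)$, so both are invertible. Thus $\eta\ne0$, and $(f_2,x)\ne(0,0)$ by \eqref{eq:eta}. When $f_1=0$ we have $\He(f)=-3f_0f_2$, which proves the first claim. In an eigenbasis of $A$, all off-diagonal entries of $B$ are nonzero, and \eqref{eq:eta} determines their products around cycles. So two such frames are conjugate by a unique element of $H(\overline\QQ)$. Being unique, this element is rational.
\end{proof}

Let $\cZ$ be the hypersurface $y^2-4x^3=\Disc(f)$. Let $\cZ^\circ\subseteq\cZ$ and $\cF^\circ\subseteq\cF$ be the loci where $\Disc(f)\ne0$, and let $\pi:\cF^\circ\to\cZ^\circ$ send a frame to its invariants.

\begin{prop}\label{prop:torsor}
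The map $\pi$ is an $H$-torsor. It is surjective on real points, and a rational point which lifts to every completion lifts to $\QQ$. Every pair over $\QQ_p$ which is good at $p$ and has $n\ne0$ is represented by a frame over $\QQ_p$.
\end{prop}

\begin{proof}
Let $(f,x,y)\in\cZ^\circ(k)$, and put $k'=k(\omega,\sqrt{\Disc f})$. The Hessian of $f$ splits over $k'$, so after acting by $\SL_2(k')$ we have $f=f_0s^3+f_3t^3$. Exchanging $\omega$ and $\omega^2$ if necessary, assume $\alpha_+\ne0$. By \eqref{eq:cardano}, a frame with these invariants gives matrices with
$$A^3=f_0,\qquad C_+^3=\alpha_+,\qquad AC_+=\omega C_+A.$$
Conversely, such matrices give a frame with these invariants, on setting $C_-=xC_+^{-1}$ and solving for $B_\pm$. So the fiber is the variety of isomorphisms from the symbol algebra $(f_0,\alpha_+)_\omega$ to the matrix algebra. This description is valid \'etale locally on $\cZ^\circ$, so $\pi$ is a torsor. Torsors under $H$ are central simple algebras of degree $3$. These split over $\RR$, and they satisfy the Hasse principle.

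Now let $k=\QQ_p$, and suppose the invariants come from a pair which is good at $p$. As $[k':k]$ is prime to $3$, it suffices to show that $(f_0,\alpha_+)$ is trivial over $k'$. We first claim that $(f_0f_3,\alpha_+)$ is trivial. Modulo cubes, $f_0f_3\equiv\alpha_+-\alpha_-$, which settles the case $\alpha_-=0$. Otherwise $\alpha_-/\alpha_+\equiv\alpha_+$, and the claim follows from the Steinberg relation for $\alpha_-/\alpha_+$. Hence $(f_0,\alpha_+)^2=(f_0/f_3,\alpha_+)$.

The field $k'(\sqrt[3]{f_0/f_3})$ is generated by any root of $g$, so it is unramified over $k'$ by Lemma~\ref{lem:local}(a). It remains to see that $3$ divides the valuation of $\alpha_+$. By Cardano's formula, $k'(\sqrt[3]{\alpha_+})$ is the splitting field of $g'$ over $k'$. By Kummer theory, we may therefore replace $g'$ by an $\SL_2(\Z_p)$-translate with $n\neq 0$. By Lemma~\ref{lem:local}(b) we can arrange that $n^2x$ is a unit. Then the $n^3\alpha_\pm$ have integral sum $n^3y$ and unit product $(n^2x)^3$, so they are units.
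\end{proof}

We turn to the integral theory.

\begin{construction}\label{cstr:level}
Write elements of $V$ as $\begin{psmallmatrix}S&\bb\\ \bc&-\Tr S\end{psmallmatrix}$, with $S$ a $2\times2$ matrix. Then $Q=\bc\bb+(\Tr S)^2-\det S$. For a column $\bb=(b_1,b_2)^t$, let $\bb^\vee$ be the row $(-b_2,b_1)$. For an integer $n\ge1$, the map
$$u_n:(S,\bb,\bc)\mapsto(S,\bb,\bc+\bb^\vee/n)$$
is a unipotent element of $\SO(V)(\QQ)$. Put $\Lambda_n=u_nV(\Z)$.

Let $L_0=\Z^3$ and $L_1=\Z^2\oplus n^{-1}\Z$. Then $\Lambda_n$ consists of the traceless maps $L_0\to L_1$ with $n\bc\equiv\bb^\vee\bmod n$. An element $\begin{psmallmatrix}P&n*\\ *&t\end{psmallmatrix}$ of the stabilizer of $(L_0,L_1)$ in $H(\widehat\Z)$ sends $(\bb,n\bc)$ to $(t^{-1}P\bb,\,tn\bc P^{-1})$ modulo $n$. So $\Lambda_n\otimes\widehat\Z$ is preserved by the subgroup $K_n=\prod_pK_{n,p}$ defined by $\det P\equiv t^2\bmod n$. Its index in $H(\widehat\Z)$ is $n^3\prod_{p\mid n}(1-p^{-3})$.

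A \emph{structure} of level $n$ is a coset $\ell\in H(\ade_f)/K_n$. By translation, it gives a lattice $\Lambda_\ell\subseteq V(\QQ)$, and lattices $L_0\subseteq L_1$ in $\QQ^3$ up to a common scalar. Structures at $p$ are defined in the same way. Concretely, a structure at $p$ consists of lattices $L_0\subseteq L_1$ with $L_1/L_0\cong\Z_p/n$, up to scaling, together with a choice of one of the congruences $n\bc\equiv\rho\,\bb^\vee$ (in an adapted basis), where $\rho\in(\Z_p/n)^\times$.
\end{construction}

\begin{prop}\label{prop:integral}
\begin{enumerate}
\item Let $(A,B)$ be a frame in $\Lambda_\ell$. There is a unique $\beta'\in\QQ/\Z$ such that $C+\beta'$ maps $L_0$ to $L_1$. Consequently $(\ell,A,B)$ determines a pair $(g,g')$ of forms with integer coefficients, where $g'$ has leading coefficient $n$ and is defined modulo $U(\Z)$. The same holds over $\Z_p$.
\item Let $p\ge5$, and let $(A,B)$ be a frame over $\QQ_p$ representing a pair $(g,g')$ which is good at $p$. Then $g'$ is determined modulo $U(\Z_p)$ by $(n,x,y)$, and exactly one structure $\ell$ of level $n$ at $p$ has $A,B\in\Lambda_\ell$.
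\end{enumerate}
\end{prop}

\begin{proof}
(a) Modulo integral matrices, the upper left block of $C$ is $\bb_A\bc_B-\bb_B\bc_A$, and $\bb_A\bb_B^\vee-\bb_B\bb_A^\vee$ is a scalar. The upper right block of $C$ is integral, and the last row lies in $n^{-1}\Z^3$. This gives $\beta'$. Finally, any map $L_0\to L_1$ has determinant in $n^{-1}\Z$.

(b) By \eqref{eq:xy}, we know $n_1^2$ and $n_1^3$ modulo $n$. This determines $n_1$ modulo $n$ unless $p$ divides both $n$ and $n_1$. In that case $p^2\nmid n$ by \eqref{eq:disc}, so $n_1\equiv0$. This proves the first claim. For the second, act by $\SL_2(\Z_p)$ to make $m$ a unit.

Suppose $p\nmid n$. We need a unique lattice, up to scaling, stable under $A$ and $B$. In an eigenbasis of $A$, the products of the entries of $B-\beta A$ around cycles are integral by \eqref{eq:eta}. So the words in $A,B$ form a bounded set, and a stable lattice exists. Its reduction is irreducible by Lemmas~\ref{lem:frames}(b) and~\ref{lem:local}(a), so it is unique up to scaling.

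Suppose $p\mid n$. For any structure containing $A,B$, comparing indices gives $L_1=AL_0$. By (a) and the first claim, $L_0$ is then stable under $A^*$ and $B^*$. The previous case applies to the frame $(A^*,B^*)$, so there is exactly one such $L_0$ up to scaling. Take this $L_0$, and put $L_1=AL_0$. The reduction of $A^*$ has rank $2$: otherwise $g'=m\det(uA^*+vB^*)$ would have $p^2\mid n$ and $p\mid n_1$. Thus $L_1/L_0\cong\Z_p/n$. By Lemma~\ref{lem:frames}(c), both $B$ and $C+\beta'$ map $L_0$ to $L_1$.

Choose an adapted basis. Since $A:L_0\to L_1$ is an isomorphism, $\bb_A$ and $n\bc_A$ are primitive. Since $Q(A)=0$, we get $n\bc_A\equiv\rho\,\bb_A^\vee\bmod n$ for a unique unit $\rho$. Put $\bc'=\bc_B-\rho\,\bb_B^\vee/n$. The upper left block of $C+\beta'$ shows that $\bb_A\bc'+a$ is integral for some scalar $a$. Multiplying on the left by $\bb_A^\vee$ shows that $a$ is integral. So $\bc'$ is integral, and $B$ satisfies the same congruence as $A$.
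\end{proof}

\section{An upper bound}

We begin with two local estimates.

\begin{lemma}\label{lem:modules}
Let $\cK$ be an \'etale cubic algebra over $\QQ_p$ with maximal order $O$, and let $\mathcal R\subseteq O$ be a lattice of index $p^j$ containing $1$. The number of lattices $L$ with $\mathcal RL\subseteq L$ and $OL=O$ is $\ll(j+1)p^j$, and is $1$ if $j=0$.
\end{lemma}

\begin{proof}
Let $p\ge5$. Such an $L$ has nonzero image in each residue field of $O$, so a proportion at least $1-3/p$ of its elements $z$ are units. Integrating over $z\in O^\times$ and replacing $L$ by $z^{-1}L$, we find that the number of $L$ is $\ll\sum_{L\ni1}[O:L]$. If $1\in L$, then $\mathcal R\subseteq L\subseteq O$. Since $O/\Z_p$ has rank $2$, at most $2p^i$ such $L$ have $[L:\mathcal R]=p^i$, and the bound follows. For $p\le3$, use instead the $z\in L$ with $zO\supseteq p^2O$. They make up at least a quarter of $L$, and only the implied constant changes.
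\end{proof}

\begin{lemma}\label{lem:structures}
Let $A\in V(\QQ_p)$ have $Q(A)=0$ and $\det A=m/n\ne0$. Suppose $A\in\Lambda_\ell$ for a structure $\ell$ at $p$, with underlying lattice $L_0$. Let $d$ be the largest power of $p$ dividing $n$ such that $(n/d)A$ preserves $L_0$. Then $d\mid m$, and $(n/d)A^2$ preserves $L_0$. The number of structures which contain $A$ and have the same $L_0$ is at most $2d^3$. It is $1$ if $d=1$, and it is at most $3p$ if $p\ne3$ and $v_p(m)=v_p(n)=1$.
\end{lemma}

\begin{proof}
We have $d=\gcd(n,n\bc)=\gcd(n,\bb)$ in $\Z_p$, and the first two claims follow from the block form of $A$. The lattice $L_0+dL_1=L_0+AL_0$ is determined. This leaves at most $2d^2$ choices for $L_1$, and one if $d=1$. Given $L_1$, the unit $\rho$ is determined modulo $n/d$. In the last case we may assume $d=p$. Then $A$ acts on $p^{-1}L_0/L_0$ with distinct eigenvalues, and $L_1/L_0$ is an eigenline.
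\end{proof}

At the real place we use Harish-Chandra's bound for orbital integrals \cite{HC}. If $A\in V(\RR)$ has centralizer $\mathbb T\subseteq H(\RR)$ and its characteristic polynomial has discriminant $\Disc(A)\ne0$, then
\begin{equation}\label{eq:HC}
\vol\{h\in\mathbb T\backslash H(\RR):|h^{-1}Ah|\le r\}\ll r^3|\Disc(A)|^{-1/2}.
\end{equation}
Here a Haar measure is fixed on each conjugacy class of maximal tori.

\begin{construction}
Give $\Omega_n=H(\QQ)\backslash H(\ade)/K_n$ the measure coming from a fixed Haar measure on $H(\RR)$ and the counting measure on structures. Its total mass is $\asymp n^3$. A point $\tau=(h,\ell)$ gives a lattice $\Lambda_\tau=h^{-1}\Lambda_\ell h\subseteq V(\RR)$ on which $Q$ is integral.

For parameters $N$ and $\xi$, let $\cM$ be the measure space of triples $(n,\tau,A)$ such that
$$n\le N,\quad\tau\in\Omega_n,\quad A\in\Lambda_\tau,\quad Q(A)=0,\quad|A|\le\xi,$$
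and $\det A$ is not the cube of a rational number. Write $m=n\det A$, a nonzero integer with $|m|\ll N\xi^3$. Put $W=N^4\xi^6$ and $\Xi=\xi+\xi^{-1}$.
\end{construction}

\begin{prop}\label{prop:mass}
For $E\ge1$, the part of $\cM$ where $\gcd(m,n)\ge E$ has measure $\lsim WE^{-1/3}$.
\end{prop}

\begin{proof}
Fix $m$ and $n$. All rational $A$ with characteristic polynomial $u^3-m/n$ are conjugate. Choose one, and identify $\QQ^3$ with the pure cubic field $\cK=\QQ[A]$. We need the measure of
$$(\cK^\times/\QQ^\times)\backslash\{(h,\ell):A\in\Lambda_\ell,\ |h^{-1}Ah|\le\xi\}.$$
Sort the structures $\ell$ by the fractional ideal $\co_\cK L_0$. The lattice $\mathcal R=\langle1,nA,nA^2\rangle$ has discriminant $-27(mn)^2$. At a prime $p$, a lattice $L_0$ with invariant $d$ as in Lemma~\ref{lem:structures} is stable under $\langle1,(n/d)A,(n/d)A^2\rangle$, which contains $\mathcal R$ with index $d^2$. By Lemmas~\ref{lem:modules} and~\ref{lem:structures}, each fractional ideal therefore accounts for $\lsim[\co_\cK:\mathcal R]\,\gamma(m,n)$ structures, where
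$$\gamma(m,n)=\prod_{p^3\mid mn}p^{\min(v_p(m),v_p(n))}.$$

By \eqref{eq:HC}, the set of $h$ has measure $\ll\mathrm{Reg}_\cK\,\xi^3n/|m|$ modulo $\co_\cK^\times$. The class number formula gives
$$|\Cl(\cK)|\,\mathrm{Reg}_\cK\,[\co_\cK:\mathcal R]\lsim|mn|.$$
So the measure for given $m,n$ is $\lsim n^2\xi^3\gamma(m,n)$. Finally, sorting $m$ and $n$ by their parts supported on the primes of $\gcd(m,n)$ gives
$$\sum_{n\le N}\sum_{0<|m|\le M}\gamma(m,n)\gcd(m,n)^{1/3}\ll NM\prod_p\big(1+O(p^{-4/3})\big)\ll NM.$$
Take $M\asymp N\xi^3$.
\end{proof}

Let $\cM(E,\delta)$ be the measure space of quadruples $(n,\tau,A,B\bmod\Z A)$ such that $(n,\tau,A)\in\cM$ has $\gcd(m,n)\le E$, and $(A,B)$ is a frame in $\Lambda_\tau$ with $B$ within distance $\delta$ of $\RR A$. By Proposition~\ref{prop:integral}(a), a quadruple determines a pair $(g,g')$ of integral forms, each modulo $U(\Z)$. Since $\Delta$ and $\He$ are invariant under $U(\RR)$, we have
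\begin{equation}\label{eq:sizes}
|\Delta|\ll W\delta^6,\qquad|\He(g)|\ll(N\xi^2\delta)^2,\qquad|\He(g')|\ll(N\xi\delta)^2.
\end{equation}
By Lemma~\ref{lem:frames}(d), the integers $\He(g)$ and $\He(g')$ are not both zero. In particular, $\cM(E,\delta)$ is empty unless $\delta\ge X^{-O(1)}$.

\begin{lemma}\label{lem:mult}
Let $c^*(g)$ and $c^*(g')$ be the parts of the contents which are supported on primes dividing $6\gcd(m,n)\gcd(\He(g),\He(g'))$. The part of $\cM(E,\delta)$ lying over $(g,g')$ has measure
$$\lsim E^3c^*(g)c^*(g')\min\Big(\frac{N\xi^3}{|m|},\Big(\frac{W\delta^6}{|\Delta|}\Big)^{1/2}\Big).$$
\end{lemma}

\begin{proof}
Assume that this part is nonempty, and normalize $g$ so that $|g_1|\le3|m|$. By Lemma~\ref{lem:frames}(d), we may fix one rational frame $(A,B)$ representing $(g,g')$. The measure is then the number of admissible structures $\ell$, times the volume of the set of admissible $h\in H(\RR)$.

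For admissible $h$, the conjugate $h^{-1}(B+rA)h$ has norm at most $\delta$ for some real $r$. The identity $f_1+3rf_0=\Tr(A^2(B+rA))$ bounds $r$ by $X^{O(1)}$. So the conjugated frame has norm $X^{O(1)}$. By Lemma~\ref{lem:frames}(b),(d) and Burnside's theorem, some nine words of bounded length in $nA,nB$ form a basis of the matrix algebra. Their Gram determinant $\Gamma$ for the trace form is a nonzero integer of size $X^{O(1)}$.

It follows that $h^{-1}h'$ has norm $X^{O(1)}$ in the adjoint representation whenever $h,h'$ are admissible. So a coset $\mathbb Th$ of a maximal torus meets the admissible set in measure $O(\log^2X)$. Now apply \eqref{eq:HC} to $A$, which has discriminant $-27m^2/n^2$. If $\Delta\neq 0$, apply it also to $C$, which has discriminant $-27\Delta/n^4$ and satisfies $|h^{-1}Ch|\ll\xi\delta$. This bounds the volume by the minimum in the statement.

By Lemma~\ref{lem:structures}, each $L_0$ underlies $\lsim E^3$ admissible structures, so it remains to count the $L_0$ prime by prime. Suppose $p\nmid6\gcd(m,n)\gcd(\He(g),\He(g'))$. If $p\nmid n$, then $L_0$ is stable under $A,B$. Otherwise $p\nmid m$, and $L_0$ is stable under $A^*,B^*$. In both cases the reduction is irreducible by Lemma~\ref{lem:frames}(b), so $L_0$ is unique up to scaling.

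At the other primes, choose $s,t,u,v\in\Z_p$ so that $m'=g(s,t)$ divides $2c(g)$ and $n'=g'(u,v)$ divides $2c(g')$. The matrices $A'=sA+tB$ and $C'=u+v(C+\beta')$ map $L_0$ to $L_1$, with determinants $m'$ and $n'$ in adapted bases. By Lemma~\ref{lem:frames}(a), the matrix $\vartheta=C'^{-1}A'$ has characteristic polynomial $u^3-m'/n'$. Taking adjugates shows that $L_0$ is stable under $\langle1,n'\vartheta,m'\vartheta^{-1}\rangle$. This lattice has discriminant $-27(m'n')^2$, and lies in the maximal order $O$ of $\QQ_p[\vartheta]$.

The span of the nine words contains $\Gamma\End(L_0)$. So any other admissible lattice can be scaled to lie between $\Gamma L_0$ and $L_0$, which leaves $O((1+v_p(\Gamma))^3)$ choices for $OL_0$ up to scaling. By Lemma~\ref{lem:modules}, each accounts for $\ll(1+v_p(m'n'))|m'n'|_p^{-1}$ lattices. The product over $p$ is $\lsim c^*(g)c^*(g')$.
\end{proof}

\begin{prop}\label{prop:short}
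\begin{enumerate}
\item The part of $\cM(E,\delta)$ where $\Delta\ne0$ and $k(\Delta)\ge k_0$ has measure
$$\lsim E^3\Big(1+\frac\xi\delta\Big)\Big(1+\frac1{\xi\delta}\Big)(W\delta^6)^\sigma k_0^{-1/2}.$$
\item The part where $\Delta=0$ has measure $\lsim E^3\,\Xi\,W\delta^2$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Put $t=W\delta^6/|\Delta|\gg1$. By Lemma~\ref{lem:vectors}(a) and \eqref{eq:sizes}, each class contains $\lsim1+t^{1/6}\xi/\delta$ possible $g$, and each class contains $\lsim1+t^{1/6}/(\xi\delta)$ possible $g'$. By Lemma~\ref{lem:mult}, the measure is
$$\lsim E^3\Big(1+\frac\xi\delta\Big)\Big(1+\frac1{\xi\delta}\Big)\sum_\Delta t^{5/6}\nu(\Delta)\nu(-27\Delta).$$
Apply Lemma~\ref{lem:nu} on dyadic ranges of $\Delta$, using $5/6<\sigma$.

(b) Write $g=c\,(k_1s+j_1t)^2(k_2s+j_2t)$, with primitive linear factors and $c=c(g)$. Then $m=ck_1^2k_2$, and $\He(g)=\varrho^2$ with $\varrho=ck_1(k_1j_2-k_2j_1)$. Define $\varrho'$ from $g'$ in the same way. By \eqref{eq:sizes}, both are $\ll Y:=N\delta\max(\xi,\xi^2)$. They are not both zero, so $Y\gg1$.

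Given $c,k_1,k_2$, there are $O(Y/c|k_1|)$ forms modulo $U(\Z)$ with $0<|\varrho|\ll Y$. Hence
$$\sum_{g:\,\varrho\ne0}\frac{c(g)}{|m|}\ll\sum_{c,k_1,k_2}\frac{Y}{c|k_1|^3|k_2|}\lsim Y.$$
If $\varrho=0$, then $k_2=\pm k_1$ and there are $O(|k_1|)$ forms. In this case $c^*(g)$ is supported on the primes of $6n\varrho'$. So for fixed $g'$ with $\varrho'\ne0$, we have $\sum_{g:\,\varrho=0}c^*(g)/|m|\lsim1$. The same bounds hold with $g$ and $g'$ exchanged. By Lemma~\ref{lem:mult}, the measure is
\[
\lsim E^3N^2\xi^3\sum_{g,g'}\frac{c^*(g)}{|m|}\cdot\frac{c^*(g')}{n}\lsim E^3N^2\xi^3Y^2\le E^3\,\Xi\,W\delta^2.\qedhere
\]
\end{proof}

We come to the main estimate. For $(n,\tau,A)\in\cM$, consider the lattice
$$\Lambda^A=(\Lambda_\tau\cap A^\perp)/(\Lambda_\tau\cap\RR A).$$
It carries the quotient norm and the integral quadratic form $Q$, of signature $(4,2)$. Let $\lambda_1\le\dots\le\lambda_6$ be its successive minima, and put $\delta_i=\min(1,\lambda_i)$. Call a nonzero isotropic vector $B\in\Lambda^A$ \emph{regular} if the frame $(A,B)$ has $\Delta\ne0$. Let $r_R$ be the number of regular vectors of length at most $R$.

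\begin{prop}\label{prop:key}
Suppose $W,E,R\ge1$ and $\delta\le1$. The integral of $r_R$ over the part of $\cM$ where $\gcd(m,n)\le E$ and $\delta_1\le\delta$ is
$$\lsim(ER)^{O(1)}\,\Xi^{9/10}\,W^{(1+9\sigma)/10}\,\delta^{1/5}.$$
\end{prop}

\begin{proof}
By integrality, there is $c_0>0$ such that two vectors of $\Lambda^A$ are orthogonal whenever the product of their lengths is less than $c_0$. An isotropic subspace has dimension at most $2$, so $\lambda_3\gg1$. Therefore $r_R\ll R^6/(\delta_1\delta_2)$.

We claim that if $r_R\ne0$, there is a regular vector of length $\ll R^2\delta_2$. This is clear if $\delta_2\gg1/R$. Otherwise, vectors $v_1,v_2$ realizing the first two minima span an isotropic plane, which is orthogonal to all vectors of length at most $R$. This plane is maximal isotropic, so it contains a regular vector. Thus $\Delta$ is a nonzero sextic form on it, and $v_2+jv_1$ is regular for some $0\le j\le6$.

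Put $Z=E^3\,\Xi\,W^\sigma$, and consider the set where $r_R\ne0$, $\delta_1\asymp t_1$ and $\delta_2\asymp t_2$. We have three bounds for its measure. It is $\lsim W$ by Proposition~\ref{prop:mass}. It is $\lsim Zt_1^2$, by both parts of Proposition~\ref{prop:short} applied to a shortest vector. It is $\lsim Z(R^2t_2)^4$, by Proposition~\ref{prop:short}(a) applied to the regular vector just found. (If $t_1\gg1$, resp.\ $R^2t_2\gg1$, the bound in question follows from the first.)

Take the geometric mean of these three bounds with weights $\frac1{10},\frac35,\frac3{10}$. The set then contributes
$$\lsim R^{O(1)}W^{1/10}Z^{9/10}(t_1t_2)^{1/5}$$
to the integral. Sum over dyadic $t_1\le\delta$ and $t_2\le1$.
\end{proof}

\begin{theorem}\label{thm:upper}
We have $\sigma=1$. Moreover, the number of pairs of classes of irreducible forms which form a good pair with $|D|\le X$ and $\min(\lambda(g),\lambda(g'))\le a$ is $\lsim a^{1/5}X$.
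\end{theorem}

\begin{proof}
We will show that the number with $X/2<|D|\le X$ and $a\le\min(\lambda(g),\lambda(g'))<2a$ is
\begin{equation}\label{eq:boot}
\lsim a^{1/5}X^{(1+9\sigma)/10}.
\end{equation}
This suffices. Indeed, dyadic summation and Lemma~\ref{lem:classes} then give $\sigma\le(1+9\sigma)/10$, so that $\sigma=1$. By \eqref{eq:norm}, we may assume that $a\gg X^{-1/4}$.

Suppose first that $\lambda(g)\le\lambda(g')$. Using a reduced basis for $|\cdot|_g$, choose $g$ in its class with $g_i\ll X^{1/4}a^{3-2i}$. As $g$ is irreducible, $m\ne0$. Put $R_0=X^\epsilon/a$. Lemma~\ref{lem:vectors}(b), with $r=m$, gives $\gg R_0^2$ choices of $g'$ modulo $U(\Z)$ in its class, each with $n\asymp X^{1/4}R_0^3$. By Proposition~\ref{prop:torsor}, each resulting pair is represented by a rational frame $(A,B)$.

At $p=2,3$ we have $p^2\nmid n$, so the invariants lie in a fixed compact subset of $\cZ^\circ(\QQ_p)$. Together with Proposition~\ref{prop:integral}(b), this shows that $q_0A,q_0B\in\Lambda_\ell$ for some structure $\ell$ of level $n$, where $q_0$ is a fixed power of $6$. At the real place,
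$$f_i\ll a^{3-2i}R_0^{-3},\qquad x\ll R_0^{-4},\qquad|\Disc(f)|\asymp R_0^{-12}.$$
So the invariants of $(R_0A/a,\,aR_0B)$ lie in a fixed compact subset of $\cZ^\circ(\RR)$. Hence $|h^{-1}Ah|\ll a/R_0$ and $|h^{-1}Bh|\ll1$ on a set of $h\in H(\RR)$ of measure $\gg1$.

Thus each choice contributes $\gg1$ to the integral of Proposition~\ref{prop:key}, with
$$N\asymp X^{1/4}R_0^3,\quad\xi\asymp a/R_0,\quad W\asymp X^{1+6\epsilon},\quad E\asymp X^\epsilon,\quad R\asymp1,\quad\delta=1.$$
These contributions have bounded overlap. Indeed, if $q_0A$ is divisible by $k$ in $\Lambda_\ell$, then $k^6\mid q_0^{12}D$, so $k$ is bounded. Hence the image of $q_0B$ in $\Lambda^A$ determines the class of $g$ up to $O(1)$ choices. By Proposition~\ref{prop:integral}(b), the triple $(n,x,y)$ determines $g'$ modulo $U(\Z)$ up to $O(1)$ choices. The number of pairs of classes is therefore
$$\ll X^{O(\epsilon)}R_0^{-2}a^{-9/5}X^{(1+9\sigma)/10},$$
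which gives \eqref{eq:boot}.

If $\lambda(g')<\lambda(g)$, reduce $g'$ instead, and apply Lemma~\ref{lem:vectors}(b) to $g$. Then use the frame representing $(g',g(s,3t))$ from Lemma~\ref{lem:frames}(c). This pair has discriminant $-27D$ and is good at every $p\ge5$, so the same argument applies.
\end{proof}

\section{The proof, and some consequences}

Fix the sign of $D$. We will prove that, for some $\theta>0$,
\begin{equation}\label{eq:goal}
\sum_{X/2<|D|\le X}(h_3(D)-1)(\kappa h_3(D)-1)=3\cdot\frac{3}{\pi^2}\cdot\frac X2+O(X^{1-\theta}).
\end{equation}
We use parameters $T=T_1<T_2<T_3<T_4$. Each is a sufficiently large fixed power of the previous one, and $T_4$ is a sufficiently small fixed power of $X$. Call a smooth function \emph{$T$-bounded} if its derivatives of each order $j\geq 0$ are $\ll_jT^{O_j(1)}$.

\begin{construction}
We define weights on pairs. Let $\phi$ be a $T$-bounded majorant or minorant of the indicator function of $\pm(1/2,1]$, with values in $[0,1]$, which agrees with it except within $1/T$ of the endpoints.

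Take the indicator function of the part of the standard fundamental domain for $\SL_2(\RR)/\SL_2(\Z)$ where the lattice has minimum at least $1/T$. Convolve it on the left with a fixed bump function of small support, to obtain $\chi_0$. In the notation of Construction~\ref{cstr:norm}, let $\chi(g)$ be the mean of $\chi_0(\gamma)$ over the choices of $\gamma$. The sum of $\chi$ over a class with trivial stabilizer lies in $[0,1]$. It equals $1$ if $\lambda(g)\ge2/T$, and $0$ if $\lambda(g)\le1/2T$.

Next, fix smooth functions $\psi_\pm\ge0$ on $\RR^2$ of integral $1$, compactly supported in $\{g_\pm>0\}$ and invariant under the stabilizer of $g_\pm$. For $g'=|\Disc g'|^{1/4}g_\pm\circ\gamma$, put
$$\psi(g')=\zeta(2)\,T^{-8}\,\psi_\pm\big(T^{-4}\gamma(1,0)^t\big).$$
This is invariant under $U(\RR)$. Set $w_\infty(g,g')=\phi(\Delta/X)\chi(g)\psi(g')$. On its support, $n$ is positive and $n\asymp N:=X^{1/4}T^{12}$.

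For $p\ge5$, let $w_p$ be the indicator function of the pairs which are good at $p$. For $p=2,3$, multiply this indicator function by $\mathbf 1[p^2\nmid n]/\mathfrak d_p(g')$. Here $\mathfrak d_p(g')$ is the proportion of primitive $e\in\Z_p^2$ with $p^2\nmid g'(e)$, which is positive by Lemma~\ref{lem:local}(c). Let $\cN_n$ be the sum of $\prod_vw_v(g,g')$ over rational pairs with $g'$ of leading coefficient $n$, taken modulo $U(\Z)$ acting on $g'$.
\end{construction}

By \eqref{eq:prim}, the weights on $g'$ sum to $1+O(1/T)$ over a class with $\lambda(g')\ge1/T$. They sum to $O(1)$ over any class. They vanish on the reducible class, because its only primitive vectors of length $O(T^4)$ are zeros of $g'$. So Lemma~\ref{lem:classes} and Theorem~\ref{thm:upper} give
\begin{equation}\label{eq:smooth}
\sum_n\cN_n=\sum_D\phi(D/X)(h_3(D)-1)(\kappa h_3(D)-1)+O(X^{1+\epsilon}T^{-1/5}).
\end{equation}

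Let $\cY_n$ be the variety of pairs with given $n$ and $\Delta\ne0$. It is a hypersurface in the coordinates $g_0,\dots,g_3,n_1,n_2,n_3$, cut out by \eqref{eq:disc}. Let $\varpi_n$ be its Gelfand--Leray form. The local densities are
$$\fs_p(n)=\int_{\cY_n(\QQ_p)}w_p|\varpi_n|,\qquad\fs_\infty(n)=\int_{\cY_n(\RR)/U(\Z)}w_\infty|\varpi_n|.$$

\begin{lemma}\label{lem:densities}
We have $\fs_p(n)=1+O(\gcd(p,n)/p^2)$ for $p\ge5$, and
$$\sum_n\prod_v\fs_v(n)=\frac3{\pi^2}X\int\phi+O(X/T).$$
\end{lemma}

\begin{proof}
Let $d\gamma$ be the standard gauge form on $\SL_2$. It gives $\SL_2(\Z_p)$ volume $1-p^{-2}$, and $\SL_2(\RR)/\SL_2(\Z)$ volume $\zeta(2)$. A computation at diagonal forms shows that, up to sign,
$$dg_0\,dg_1\,dg_2\,dg_3=\tfrac12\,d\gamma\,d\Delta,\qquad dn\,dn_1\,dn_2\,dn_3=\tfrac32\,d\gamma\,d\Delta.$$

Fix $\Delta\in\mathcal D_p$. By Delone--Faddeev, the sum of $1/|\mathrm{Stab}|$ over the $\SL_2(\Z_p)$-orbits of forms $g$ of discriminant $\Delta$ is $2\sum1/|\mathrm{Aut}|$, taken over cubic rings of that discriminant. If $\Delta$ is a square, the rings are $\Z_p^3$ and the unramified cubic extension. Otherwise the only ring is the product of $\Z_p$ and a quadratic ring. In both cases the sum is $1$. So integrating out $g$ contributes the constant $|2|_p^{-1}(1-p^{-2})$.

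For $p\ge5$, it follows that $\fs_p(n)$ is $1-p^{-2}$ times the probability that $p^2$ does not divide \eqref{eq:disc}. If $p\nmid n$, we can translate to make $n_1=0$, and this probability is $1+O(p^{-2})$. It is always $1+O(1/p)$, and it depends only on $\min(v_p(n),2)$. This proves the first claim.

Since $\vol(\mathcal D_p)=|2|_p(1-p^{-2})$, the forms $g$ with $\Delta\in\mathcal D_p$ have volume $(1-p^{-2})^2$. The same then holds for $g'$ if $p\ne3$. It also holds for $p=3$, as follows. If $n$ is a unit, translate to make $n_1=0$; then $9\nmid\Delta$ with probability $22/27$. The case where $n_3$ is a unit is symmetric. If $3$ divides $n$ and $n_3$, the probability is $16/27$. The total is $\frac89\cdot\frac{22}{27}+\frac19\cdot\frac{16}{27}=(\frac89)^2$. The extra factors in $w_2$ and $w_3$ have mean $1$ on each $\SL_2(\Z_p)$-orbit. Therefore
$$\prod_p\int_{\Z_p}\fs_p(n)\,dn=\prod_p|2|_p^{-1}(1-p^{-2})^3=2\zeta(2)^{-3}.$$
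At the real place, the orders of the stabilizers of $g$ and $g'$ have product $3$, so
$$\int\fs_\infty(n)\,dn=\tfrac12\cdot\tfrac32\cdot\tfrac13\,\zeta(2)^2\,\big(1+O(T^{-2})\big)\,X\int\phi.$$

Finally, $\fs_2\fs_3$ is periodic with fixed period. Also $\prod_{p\ge5}\fs_p(n)=\sum_{d\mid n}a_d$, with $a_d\ll d^{-1/2+\epsilon}$ supported on $d$ prime to $6$. So $\sum_{n\le Y}\prod_p\fs_p(n)=2\zeta(2)^{-3}Y+O(Y^{1/2+\epsilon})$. The function $\fs_\infty(n)$ is $X/N$ times a $T$-bounded function of $n/N$. Partial summation finishes the proof, since $1/2\zeta(2)=3/\pi^2$.
\end{proof}

We will now express $\cN_n$ and $\prod_v\fs_v(n)$ as two averages of one theta series. Let $G=\Spin(V)$. The map $\SL_3\to G$ factors through $H$, because the center of $\SL_3$ has odd order. The unipotent element $u_n$ lifts to $G(\QQ)$, and from now on we regard it as an element of $G(\ade_f)$. Write $\EE_H$ and $\EE_G$ for the means over $H(\QQ)\backslash H(\ade)$ and $G(\QQ)\backslash G(\ade)$. Give each $H(\QQ_v)$ the measure defined by an integral gauge form $\varpi_H$, so that $\vol(K_{n,p})=|n|_p^3(1+O(p^{-2}))$.

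\begin{construction}\label{cstr:test}
By \eqref{eq:xy}, the coordinates $(f,x,y)$ and $\beta'$ identify $\cY_n$ with $\cZ^\circ\times\mathbf A^1$, and $U$ acts by translating $\beta'$. Let $w_{n,p}$ be the function on $\cZ^\circ(\QQ_p)$ obtained by summing $w_p$ over $\beta'\in\QQ_p/\Z_p$. Let $w_{n,\infty}$ be the function induced by $w_\infty$. Then $\cN_n=\sum_{z\in\cZ^\circ(\QQ)}\prod_vw_{n,v}(z)$. We lift these functions to functions $F_{n,v}\geq 0$ on $\cF(\QQ_v)$.

For $p\ge5$, let $F_{n,p}$ be the indicator function of the frames in $\Lambda_n\otimes\Z_p$ with $\Delta=n^4\Disc(f)\in\mathcal D_p$. By Proposition~\ref{prop:integral}, its integral over the $H(\QQ_p)$-orbit above $z$ is $\vol(K_{n,p})w_{n,p}(z)$.

For $p=2,3$, the functions $w_{n,p}$ are locally constant with compact support, and only finitely many of them occur. By Proposition~\ref{prop:torsor}, we can choose for each of them a locally constant, compactly supported $F_{n,p}$ whose orbital integrals are given by $w_{n,p}$.

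At the real place, every $\mathbf f\in\cF^\circ(\RR)$ has a closed orbit and trivial stabilizer. By Kempf--Ness theory \cite{RS}, the function $h\mapsto|h^{-1}\mathbf f|^2$ on $H(\RR)/\SO_3$ has a unique critical point $\mathrm{kn}(\mathbf f)$, which is a nondegenerate minimum. Let $F_{n,\infty}(\mathbf f)$ be $w_{n,\infty}(\pi\mathbf f)$ times a fixed bump function of $\mathrm{kn}(\mathbf f)$ of integral $1$. Its orbital integrals are given by $w_{n,\infty}$. The map $(\pi,\mathrm{kn})$ is proper, smooth and semialgebraic. The function $w_{n,\infty}$ is $T$-bounded, and $|z|$ and $|\Disc f|^{-1}$ are $T^{O(1)}$ on its support. By the {\L}ojasiewicz inequality, $F_{n,\infty}$ is $T$-bounded and supported on frames of norm $T^{O(1)}$.

Put $F_n=\prod_vF_{n,v}$ and $c_n=\prod_{p\ge5}\vol(K_{n,p})^{-1}\ll n^3$. For a function $F$ on $\cF(\ade)$ and $\mathsf g\in G(\ade)$, put
$$\Theta_F(\mathsf g)=\sum_{\mathbf f\in\cF(\QQ)}F(\mathsf g^{-1}\mathbf f).$$
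\end{construction}

\begin{lemma}\label{lem:averages}
We have $\cN_n=3c_n\,\EE_H\Theta_{F_n}$ and $\prod_v\fs_v(n)=c_n\,\EE_G\Theta_{F_n}$. Moreover, for $p\ge5$, the frames in $u_n\cF(\Z_p)$ with $p^2\mid\Delta$ have volume $O(\gcd(p,n)/p^2)$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:torsor}, each $z$ contributing to $\cN_n$ lifts to exactly one $H(\QQ)$-orbit of frames, and this orbit is free. The first formula follows by unfolding, since $\PGL_3$ has Tamagawa number $3$ \cite{We}.

The stabilizer of a frame in $G$ is an extension of the spin group of an isotropic quaternary form by a unipotent group. By Witt's theorem and the surjectivity of the spinor norm of this form, $G$ acts transitively on the rational and on the adelic points of $\cF$. Both $G$ and the stabilizer have Tamagawa number $1$ \cite{We}. Unfolding gives $\EE_G\Theta_F=\int_{\cF(\ade)}F|\varpi_\cF|$, where $\varpi_\cF$ is the Gelfand--Leray form on $\cF$.

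Let $\varpi_\cZ$ be the Gelfand--Leray form on $\cZ$. Both $\varpi_\cF/\varpi_H$ and $\varpi_\cZ$ are nowhere zero on $\cZ^\circ$, and both have degree $10$ under the scaling of frames. The cone $\cZ$ is normal and $\cZ\smallsetminus\cZ^\circ$ is irreducible, so a unit of degree $0$ on $\cZ^\circ$ is constant. The two forms thus agree up to a fixed rational number. By \eqref{eq:xy}, we also have $\varpi_n=\pm n^3\,\varpi_\cZ\wedge d\beta'$. Every point in the support of $w_{n,v}$ lifts to $\cF(\QQ_v)$, so the second formula follows from the product formula.

For $p$ outside a fixed finite set, the same comparison gives $\int F_{n,p}=(1+O(p^{-2}))\fs_p(n)$. Since $\cF(\Z_p)$ has volume $1+O(p^{-2})$, the last claim follows from Lemma~\ref{lem:densities}.
\end{proof}

To compare the two averages we use the following case of \cite[Theorem 1.5]{EMMV}.

\begin{theorem}[Einsiedler--Margulis--Mohammadi--Venkatesh]\label{thm:EMMV}
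Let $\iota:\widetilde H\to G$ be a homomorphism with finite kernel between simply connected semisimple $\QQ$-groups, whose image is a maximal connected subgroup over $\overline\QQ$. For $\mathsf g\in G(\ade)$, let $Y=\iota(\widetilde H(\QQ)\backslash\widetilde H(\ade))\mathsf g$, with its invariant probability measure. There is $\kappa_0>0$ such that, for smooth compactly supported $\varphi$ on $G(\QQ)\backslash G(\ade)$,
$$\Big|\int_Y\varphi-\EE_G\varphi\Big|\ll\vol(Y)^{-\kappa_0}\mathcal S(\varphi).$$
Here $\mathcal S$ is an adelic Sobolev norm. The number $\vol(Y)^{-1}$ is the measure of the intersection of $\mathsf g^{-1}\iota(\widetilde H(\ade))\mathsf g$ with a fixed bounded open neighborhood of the identity, for the Haar measure giving $Y$ mass $1$. The constants depend only on $G$ and these fixed choices.
\end{theorem}

The norm $\mathcal S(\varphi)$ is bounded polynomially in terms of the level of $\varphi$, the height of its support in the cusp, and finitely many of its derivatives \cite[Appendix A]{EMMV}. The theorem applies to $\SL_3\to G$. Indeed,
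$$\mathfrak{so}(V)=\mathfrak{sl}_3\oplus\mathrm{Sym}^3(\mathrm{std})\oplus\mathrm{Sym}^3(\mathrm{std})^*.$$
A connected subgroup containing $H$ acts irreducibly on $V$, so it is reductive, and its Lie algebra is a self-dual $H$-module. It is therefore $H$ or $G$.

\begin{prop}\label{prop:compare}
We have $\sum_{n\asymp N}n^3\,\big|\EE_H\Theta_{F_n}-\EE_G\Theta_{F_n}\big|\ll X/T$.
\end{prop}

\begin{proof}
We may discard the $n$ with $F_n=0$, so that $4,9\nmid n$. To $\mathsf g\in G(\ade)$ attach the lattice
$$\Lambda=\mathsf g_\infty^{-1}\big(V(\QQ)\cap\mathsf g_f(\Lambda_n\otimes\widehat\Z)\big).$$
On $H(\ade)$ this is the lattice $\Lambda_\tau$, and $n^3\EE_H$ is comparable to integration over $\Omega_n$. Every frame contributing to $\Theta_{F_n}(\mathsf g)$ lies in $q_0^{-1}\Lambda$, for a fixed power $q_0$ of $6$. Whenever we apply the previous section, we apply it to the frame multiplied by $q_0$.

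We make two truncations. Let $\Psi$ be the indicator function of the lattices with minimum at least $1/T_2$, smoothed by a fixed bump function on $G(\RR)$. Next, define $F_n'$ by replacing $\prod_{p\ge11}F_{n,p}$ with the indicator function of $\prod_{p\ge11}u_n\cF(\Z_p)$ times
$$\sum_{q\le T_4,\ q^2\mid\Delta,\ \gcd(q,210)=1}\mu(q).$$
Without the restriction $q\le T_4$, this would give back $F_n$. There are four errors to bound.

\emph{(1) The cusp, for $H$.} Consider a frame contributing to $(1-\Psi)\Theta_{F_n}$ at a point of $H(\ade)$. It represents a good pair with $\chi(g)\ne0$. Apply Lemma~\ref{lem:vectors}(b) to $g$, with $r=n$. After a change of basis of size $(TX^\epsilon)^{O(1)}$, the frame $(A,B)$ has $\det A$ not a cube and $\gcd(m,n)\le X^\epsilon$.

The lengths of $A$ and $B$ are at most $(TX^\epsilon)^{O(1)}$. They are at least $(TX^\epsilon)^{-O(1)}$, because $|\Disc f|\ge T^{-O(1)}$. As in the proof of Theorem~\ref{thm:upper}, $q_0A$ has bounded divisibility in $\Lambda$. So $(A,B\bmod\RR A)$ determines the original frame up to $(TX^\epsilon)^{O(1)}$ choices. A shortest vector of $\Lambda$ has length $\ll1/T_2$. It is therefore orthogonal to $A$ and does not lie in $\RR A$, whence $\delta_1\ll1/T_2$. Proposition~\ref{prop:key}, with $\sigma=1$, gives
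$$\sum_nn^3\,\EE_H(1-\Psi)\Theta_{F_n}\lsim X\,T^{O(1)}T_2^{-1/5}.$$

\emph{(2) The sieve, for $H$.} A frame contributing to $\Psi\Theta_{|F_n-F_n'|}$ at a point of $H(\ade)$ has $k(\Delta)>T_4$ and weight $\lsim T^{O(1)}$. It represents a pair which is good at $7$. By Lemma~\ref{lem:local}(d), after a bounded change of basis, $\det A$ is not a cube. On the support of $\Psi$, there are $T_2^{O(1)}$ possible $B$ for each $A$. Use Proposition~\ref{prop:mass} if $\gcd(m,n)>T_3$, and Proposition~\ref{prop:short}(a) otherwise, with $\xi,\delta=T^{O(1)}$. This gives
$$\sum_nn^3\,\EE_H\Psi\Theta_{|F_n-F_n'|}\lsim X\big(T_2^{O(1)}T_3^{-1/3}+T_3^{O(1)}T_4^{-1/2}\big).$$

\emph{(3) Both truncations, for $G$.} By Lemma~\ref{lem:averages},
$$\EE_G\Theta_{|F_n-F_n'|}\ll T^{O(1)}\sum_{q>T_4}\gcd(q,n)q^{-2+\epsilon}\lsim T^{O(1)}T_4^{-1}.$$
Let $a_1\le a_2\le a_3\ll 1$ be the first three minima of $\Lambda$. The others are $\gg1$, so $\Theta_{F_n}\ll T^{O(1)}(a_1a_2a_3)^{-2}$. The distribution of $\Lambda$ does not depend on $n$. On a Siegel set, the Haar measure is comparable to $a_1^6a_2^4a_3^2\prod_ida_i/a_i$, so $(a_1a_2a_3)^{-3}$ is integrable. Hence
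$$\EE_G(1-\Psi)\Theta_{F_n}\ll T^{O(1)}T_2^{-1}.$$

\emph{(4) Equidistribution.} Put $\varphi(\mathsf g)=(\Psi\Theta_{F_n'})(\mathsf gu_n^{-1})$. This has the effect of replacing $\Lambda_n$ by the fixed lattice $V(\Z)$. The discriminant $\Delta$ is an integral polynomial on $\Lambda_n\times\Lambda_n$, and $u_n$ stays in a compact set at $2$ and $3$. So the term of $\varphi$ indexed by $q$ has level $O(q^2)$. It is $T_2$-bounded, and supported where the minimum of the lattice is $\gg1/T_2$. Thus $\mathcal S(\varphi)\ll T_4^{O(1)}$.

Since $\ade^\times=\QQ^\times\RR_{>0}\widehat\Z^\times$, the mean $\EE_H(\Psi\Theta_{F_n'})$ is the average over $h\in H(\widehat\Z)$ of the integrals of $\varphi$ over the sets
$$Y=\iota\big(\SL_3(\QQ)\backslash\SL_3(\ade)\big)hu_n.$$
For $p\ge5$, the stabilizer of $\Lambda_n\otimes\Z_p$ in $H(\QQ_p)$ is $K_{n,p}$, by the uniqueness in Proposition~\ref{prop:integral}(b). Its preimage in $\SL_3(\QQ_p)$ lies in $\SL_3(\Z_p)$ and fixes a point of $\PP^2(\Z_p/n)$. Therefore $\vol(Y)\gg n^2\gg X^{1/2}$, and Theorem~\ref{thm:EMMV} gives
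$$\big|\EE_H(\Psi\Theta_{F_n'})-\EE_G(\Psi\Theta_{F_n'})\big|\ll T_4^{O(1)}X^{-\kappa_0/2}.$$

Since $\sum_{n\asymp N}n^3\ll XT^{48}$, our choice of parameters makes each of the four contributions $O(X/T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:averages}, Proposition~\ref{prop:compare} and Lemma~\ref{lem:densities} give
$$\sum_n\cN_n=3\cdot\frac3{\pi^2}X\int\phi+O(X/T).$$
Insert this in \eqref{eq:smooth}, once for a majorant $\phi$ and once for a minorant. This proves \eqref{eq:goal}. Summing dyadically, the mean of $(h_3-1)(\kappa h_3-1)$ is $3$, with a power saving. By the Davenport--Heilbronn theorem, the mean of $h_3$ is $1+1/\kappa$, again with a power saving \cite{BBP}. Now
$$\kappa h_3^2=(h_3-1)(\kappa h_3-1)+(\kappa+1)h_3-1.$$
So the mean of $\kappa h_3^2$ is $2+(\kappa+1)^2/\kappa$, which equals $6$ for $\kappa=1$ and $22/3$ for $\kappa=3$. The number of surjections onto $(\Z/3)^2$ is $(h_3-1)(h_3-3)$, which gives the last claim.
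\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:div}]
For every power $h$ of $3$,
$$16\cdot\mathbf 1[h=1]\le(h-3)(h-9),\qquad12\cdot\mathbf 1[h=3]\ge(h-1)(9-h).$$
For $h=h_3(D)$, the two right-hand sides have means $9$ and $5$ over $D<0$. They have means $121/9$ and $17/9$ over $D>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cubic}]
There are $(h_3(D)-1)/2$ cubic fields of discriminant $D$, so the first claim follows from Corollary~\ref{cor:div}. By a theorem of Gerth \cite{Ge}, each such field $K$ has $|\Cl(K)[3]|=h_3(D)/3$. The required mean is therefore the mean of $h_3(h_3-1)/3$ divided by that of $h_3-1$.
\end{proof}

\begin{remark}
The mean in \eqref{eq:goal} is the same for both signs of $D$, and it arises as the Tamagawa number of $\PGL_3$. We have made no attempt to compute $\theta$. Two moments do not determine the distribution of the $3$-rank, and in particular we do not prove that rank $2$ occurs with positive density.
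\end{remark}

\end{document}
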